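\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bB}{\mathbf{B}}
\DeclareMathOperator*{\essinf}{ess\,inf}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title{A quenched Aronson estimate for the Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
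We prove two-sided pointwise bounds on the fundamental solution of the incompressible Kraichnan model in a typical realization of the velocity. They hold at every time and distance, uniformly in the molecular diffusivity, whenever the H\"older exponent $\alpha$ of the velocity is below $1/2$. At zero diffusivity the tails are stretched exponential with power $(2-2\alpha)/(1-2\alpha)$, hence lighter than Gaussian, and no estimate of this type holds for $\alpha\geq1/2$.
\end{abstract}

\section{Introduction}

In this paper we estimate the fundamental solution $\theta(y,t)=k_t(x,y)$ of the Kraichnan model of turbulent transport \cite{Kra68},
\begin{equation}\label{eq:spde}
d\theta+\nabla\cdot(\theta\circ dW)=\kappa\Delta\theta\,dt\quad\text{in }\R^d\times(0,\infty),\qquad\theta(\cdot,0)=\delta_x.
\end{equation}
Here $d\geq2$ and $\kappa\in[0,1]$. The velocity is Gaussian, divergence free and white in time, with spatial H\"older exponent $\alpha\in(0,1)$ (see Assumption \ref{ass:noise}). Our estimates are \emph{quenched}: they describe the solution for a fixed velocity field.

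Because the velocity is rough, a point mass spreads even when $\kappa=0$. This was predicted in \cite{BGK98} and proved by Le Jan and Raimond \cite{LJR02}. Drivas, Galeati and Pappalettera \cite{DGP25} established Richardson's law for the variance of the resulting cloud, and their estimates show that the cloud has a bounded density. The rough velocity thus acts like a diffusion.

For a uniformly parabolic equation in divergence form, Aronson's two-sided Gaussian bound \cite{Aro67} gives the full shape of the fundamental solution. To our knowledge the corresponding problem for \eqref{eq:spde} has remained open: neither a pointwise lower bound nor the rate of decay at infinity was known, at $\kappa=0$ or uniformly in $\kappa$. Averaging does not reveal the answer, since $\E k_t$ is a Gaussian with variance of order $t$ for every $\alpha$.

We solve this problem in the whole range of $\alpha$ in which an estimate of Aronson type is possible. Set
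\begin{equation}\label{eq:exponents}
\beta=2-2\alpha,\qquad \ell_t=\max\big\{\min\{t^{1/\beta},t^{1/2}\},(\kappa t)^{1/2}\big\},
\end{equation}
and, for $\alpha<1/2$,
\begin{equation}\label{eq:rate}
\gamma=\frac{\beta}{\beta-1}=\frac{2-2\alpha}{1-2\alpha}>2,\qquad I(v)=\min\big\{\max\{v^2,v^\gamma\},v^2/\kappa\big\},
\end{equation}
where the last entry is omitted if $\kappa=0$. Let $\bar X_t=\int y\,k_t(x,y)\,dy$ be the centre of mass of the cloud.

\begin{theorem*}[Theorem \ref{thm:main} and Corollary \ref{cor:critical} below]
Let $W$ satisfy Assumption \ref{ass:noise}, and fix $t>0$ and $x\in\R^d$.
\begin{enumerate}
\item[i)] Let $\alpha<1/2$ and $\kappa\in[0,1]$. There is a random variable $\mathcal E\geq0$, with $\E\mathcal E^p\leq C_p$ for every $p\geq1$, such that almost surely, for almost every $y$,
\[
\frac1{\ell_t^{d}}\exp\Big(-Ct\,I\Big(\frac{|y-\bar X_t|}{t}\Big)-\mathcal E\Big)\leq k_t(x,y)\leq\frac1{\ell_t^{d}}\exp\Big(-ct\,I\Big(\frac{|y-\bar X_t|}{t}\Big)+\mathcal E\Big).
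\]
The positive constants $c,C,C_p$ do not depend on $\kappa$, $t$ or $x$.
\item[ii)] Let $\alpha\geq1/2$ and $\kappa=0$. Almost surely, there are no $c,C,q\in(0,\infty)$ such that $k_t(x,y)\geq c\exp(-C|y|^q)$ for almost every $y$.
\end{enumerate}
\end{theorem*}

As in Aronson's theorem, the constants $c$ and $C$ differ. We do not determine the exact decay in case ii).

\subsection{Structure of the paper}

The rest of this section describes some consequences, the method of proof and earlier work. Section \ref{sec:prelim} fixes the model, recalls its solution theory and collects estimates on the separation of two particles. Section \ref{sec:main} contains the proof. We first set up a Moser iteration, which turns bounds on mass into pointwise bounds, and then prove the upper and the lower estimate in turn.

\subsection{Applications to turbulent dispersion, methods and relevant literature}

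\noindent\emph{\textbf{Applications to turbulent dispersion.}}

\noindent
For $\kappa=0$ and $t\leq1$, the theorem says that a puff released from a point has the profile
\[
t^{-d/\beta}\exp\Big(-\big(|y-\bar X_t|/t^{1/\beta}\big)^{\gamma}\Big),
\]
up to constants in the exponent and a random prefactor. The width is Richardson's. The shape differs from Richardson's averaged law of pair separations, whose tail has the power $\beta<2$ in place of $\gamma>2$.

For $\kappa>0$ the function $I$ has three regimes. Speeds below $1$ are governed by the eddy diffusivity, and speeds above $\kappa^{-(1-2\alpha)/(2\alpha)}$ by the molecular diffusivity. The anomalous power $\gamma$ holds in between.

The same function governs the spreading of a substance that grows at rate $g>0$, and so has density $e^{gt}k_t$. Along integer times, $\mathcal E$ and $\bar X_t$ are almost surely $o(t)$ by the Borel--Cantelli lemma. Hence, up to null sets, the region $\{e^{gt}k_t(x,\cdot)\geq1\}$ eventually lies between two balls with radii comparable to $v_gt$, where
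\[
v_g=\max\big\{\min\{g^{1/2},g^{1/\gamma}\},(\kappa g)^{1/2}\big\}.
\]
The averaged equation would give the speed $g^{1/2}$ for all $g$.

\bigskip
\noindent\emph{\textbf{Overview of the methods.}}

\noindent
The value of $\gamma$ has a simple heuristic explanation. During a time $r^\beta$ a particle spreads over a distance $r$, so it can gain a distance of order $r$ in a chosen direction by giving up half of its probability. After $N$ such choices in time $t$ it has gained $R=N(t/N)^{1/\beta}$, and inverting gives $N=(R/t^{1/\beta})^\gamma$.

The upper bound must exclude all better strategies, including those that use the future of the velocity at every scale. We follow the particle with a hierarchy of tracers, one for each dyadic scale. A tracer moves with the fluid and jumps back to the particle when it has fallen too far behind. Its relative entropy is controlled by its jumps, and chaining along the finer tracers controls the jumps by their entropies. The resulting inequalities close (Proposition \ref{prop:entropy}).

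For the lower bound we use the choices above to steer one particle onto another, and then merge the two (Proposition \ref{prop:coupling}). After time reversal, this shows that the density is too small only on a set of very small measure. A Moser iteration, localized around a moving particle, then removes the exceptional set.

\bigskip
\noindent\emph{\textbf{Overview of the literature.}}

\noindent
The closest work is \cite{DGP25}. For $\kappa=0$ and $t<1$ it proves $\E\|k_t(x,\cdot)\|_2^2\leq Ct^{-d/\beta}$, and an $L^2$ to $L^\infty$ estimate with an arbitrarily small loss in the exponent. An iterative gain of integrability for active scalars appears in \cite{GLP26}. Proposition \ref{prop:moser} is a version of these results, which we prove because we need it without loss and uniformly in $\kappa$ and $t$. Sobolev regularization is studied in \cite{GGM24,DGP25,Sob26}. Heat kernel and Nash estimates for the averaged two-point motion go back to Hakulinen \cite{Hak03} and Rowan \cite{Row24}, and Lemma \ref{lem:two} is of this kind. For smooth velocities and fixed $\kappa>0$, a quenched local limit theorem is proved in \cite{DG22}. Quenched and averaged large deviations are known to differ in solvable one-dimensional models \cite{BC17}.

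Several of our tools are borrowed. The relation $\gamma=\beta/(\beta-1)$ is familiar from diffusions on fractals \cite{BP88}, where $\beta>2$. Cranston, Scheutzow and Steinsaltz proved linear growth of sets under smooth flows, from below by repeatedly selecting advanced points \cite{CSS99} and from above by chaining \cite{CSS00}. Chaining with information in place of covering numbers appears in \cite{AAV18}. For conservative SPDEs, Moser iteration \cite{Mos64} is used in \cite{DFG20,CF23} to bound the deficit of a solution below a given level, and so to obtain lower bounds with high probability. It plays the same role in Proposition \ref{prop:lower}.

\section{Preliminaries and solution theory}\label{sec:prelim}

\subsection{Hypotheses and notations}

\begin{assumption}[Assumptions on the noise]\label{ass:noise}
Let $d\geq2$ and $\alpha\in(0,1)$. The field $W$ is centred Gaussian, with $\E[W(t,x)\otimes W(s,y)]=(t\wedge s)\Gamma(x-y)$ and
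\[
\Gamma(z)=\int_{\R^d}\cos(\xi\cdot z)\Big(\mathrm{Id}-\frac{\xi\otimes\xi}{|\xi|^2}\Big)\frac{d\xi}{(1+|\xi|^2)^{d/2+\alpha}}.
\]
\end{assumption}

This assumption is in force throughout. Constants $c,C$ are positive and depend only on $d$, $\alpha$ and any parameter written as a subscript. We write $B(x,R)$ for the open ball and $B_R=B(0,R)$.

The strength of the relative noise at distance $r$ is
\[
\omega(r)=\max\{(r\wedge1)^\alpha,\sqrt\kappa\}\leq1.
\]
From \eqref{eq:exponents} we have, for $\rho\geq1$,
\begin{equation}\label{eq:scaling}
\ell_t=\sqrt t\,\omega(\ell_t),\qquad\omega(\rho r)\leq\rho^\alpha\omega(r),\qquad\rho^{1/2}\ell_t\leq\ell_{\rho t}\leq\rho^{1/\beta}\ell_t.
\end{equation}
For $\alpha<1/2$ we put $\Phi(t,R)=tI(R/t)$. The function $N\mapsto N\ell_{t/N}$ is increasing, and $\Phi(t,\cdot)$ is its inverse. Moreover $\Phi$ decreases in $t$, and for $\rho\geq1$
\begin{equation}\label{eq:Phi}
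\Phi(t,\ell_t)=1,\qquad\rho^2\leq\frac{\Phi(t,\rho R)}{\Phi(t,R)}\leq\rho^\gamma,\qquad\Phi(t/2,R)\leq C\Phi(t,R).
\end{equation}

\subsection{The flow of kernels}

Let $W^n$ be the part of $W$ with frequencies $|\xi|\leq n$, and let $\Gamma^n$ be its covariance. Define $\kappa_n\downarrow\kappa$ by $\Gamma(0)-\Gamma^n(0)=2(\kappa_n-\kappa)\mathrm{Id}$. For an independent Brownian motion $\mathsf B$, the equation
\begin{equation}\label{eq:sde}
dX_t=W^n(dt,X_t)+\sqrt{2\kappa_n}\,d\mathsf B_t,\qquad X_s=x,
\end{equation}
has the same It\^o and Stratonovich forms. It generates a flow of volume preserving diffeomorphisms, whose inverse solves the same equation with the noises reversed in time and in sign \cite[Chapter 4]{Kun90}. Let $K^n_{s,t}(x,\cdot)$ be the law of $X_t$ given $W$. Its mean is the heat kernel $P_{t-s}$ with generator $\frac12\Gamma(0):D^2+\kappa\Delta$.

By \cite[Theorem 3.2]{LJR02} there is a unique adapted family of Markov operators $K_{s,t}$ that solves \eqref{eq:spde} in mild It\^o form and satisfies $\E(K_{s,t}f)^2\leq P_{t-s}f^2$. It has the flow property and is given by an explicit Wiener chaos series. This family is what we mean by the solution of \eqref{eq:spde}. Translation covariance defines $K_{s,t}(x,\cdot)$ for every $x$.

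\begin{proposition}\label{prop:flow}
For all $s<t<u$ and $x$, almost surely $K^n_{s,t}(x,\cdot)\to K_{s,t}(x,\cdot)$ weakly. Furthermore:
\begin{itemize}
\item[(i)] $K_{s,t}$ depends only on the increments of $W$ in $[s,t]$, its law is invariant under translations of space and time, $\E K_{s,t}=P_{t-s}$, and $K_{s,u}(x,\cdot)=K_{s,t}K_{t,u}(x,\cdot)$ almost surely;
\item[(ii)] almost surely $K_{s,t}$ preserves Lebesgue measure;
\item[(iii)] the law of the random measure $dx\,K_{s,t}(x,dy)$ is invariant under the exchange of $x$ and $y$.
\end{itemize}
\end{proposition}

\begin{proof}
The chaos series of $K^n$ is obtained from that of $K$ by deleting the terms that involve a frequency above $n$. Thus $K^n=\E[K\,|\,W^n]$, and the martingale convergence theorem applies. Item (i) is part of the construction. Items (ii) and (iii) hold for $K^n$ by the stated properties of \eqref{eq:sde}. They pass to the limit because $K^n_{s,t}f\to K_{s,t}f$ in $L^1(dx\otimes\P)$ for $f\in C_c(\R^d)$.
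\end{proof}

For a measure $\mu$ we write $S_{s,t}\mu=\int\mu(dx)K_{s,t}(x,\cdot)$, and we identify absolutely continuous measures with their densities. By (ii), $S_{s,t}$ is a positive operator on functions that preserves constants and integrals. It therefore contracts every $L^p$, and
\begin{equation}\label{eq:jensen}
(S_{s,t}f)^p\leq S_{s,t}(f^p)\qquad\text{for }f\geq0,\ p\geq1.
\end{equation}

\subsection{The two-point motion}

Given $W$, let $Y$ and $Y'$ be independent with laws $K_{0,t}(x+z,\cdot)$ and $K_{0,t}(x,\cdot)$. We denote by $q_t(z,\cdot)$ the unconditional law of $Y-Y'$.

\begin{lemma}\label{lem:two}
For every $t>0$ the following hold.
\begin{itemize}
\item[(i)] $q_t(z,dw)\leq C\ell_t^{-d}\,dw$.
\item[(ii)] $\big(\int|w-z|^pq_t(z,dw)\big)^{1/p}\leq C_p\,\ell_t(1+|z|/\ell_t)^\alpha$ for $p\geq2$.
\item[(iii)] Let $0<\delta\leq R$ and $0\leq a\leq2R$. Then $q_t(z,\{|w|>a+\delta\})$ for $|z|\leq a$, and $q_t(z,\{|w|<a-\delta\})$ for $|z|\geq a$, are at most $C\exp\big(-c\delta^2/(t\,\omega(R)^2)\big)$.
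\item[(iv)] If $L\geq1$ and $|z|\leq L\ell_t$, then $q_t(z,dw)\geq c_L\ell_t^{-d}\,dw$ on $B_{L\ell_t}$.
\end{itemize}
\end{lemma}

\begin{proof}
Each statement is stable under weak limits, so it suffices to treat $K^n$ for large $n$. The difference $Z$ of two solutions of \eqref{eq:sde} with independent $\mathsf B$ is a martingale with $d\langle Z\rangle=2Q(Z)\,dt$, where $Q=\Gamma(0)-\Gamma^n+2\kappa\,\mathrm{Id}$. Since $Q$ is divergence free, the generator is $\nabla\cdot Q\nabla$, and the semigroup $\Pi_t$ of $Z$ is symmetric. We have
\begin{equation}\label{eq:Q}
c\,\omega(|z|)^2\,\mathrm{Id}\leq Q(z)\leq C\omega(|z|+1/n)^2\,\mathrm{Id}.
\end{equation}
The upper bound follows from $1-\cos u\leq\min\{2,u^2\}$. For the lower bound use $\Gamma(0)-\Gamma^n(z)\geq\frac12(\Gamma(0)-\Gamma(z))$, keep only the frequencies with $1\leq(|z|\wedge1)|\xi|\leq2$, and rescale.

(i) We follow Nash \cite{Nas58}. Let $\mathcal D(f)=\int\nabla f\cdot Q\nabla f$. On a cube of side $r$, the Sobolev--Poincar\'e and H\"older inequalities give
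\[
\|f-\bar f\|_{2}\leq C\|\nabla f\|_{2d/(d+2)}\leq C\|\omega(|\cdot|)\nabla f\|_2\,\|\omega(|\cdot|)^{-1}\|_d,
\]
where $\bar f$ is the average over the cube. The last factor is at most $Cr/\omega(r)$, by \eqref{eq:scaling} and $\alpha<1$. Summing over a tiling with $r=\ell_s$ gives
\[
\|f\|_2^2\leq Cs\,\mathcal D(f)+\ell_s^{-d}\|f\|_1^2.
\]
By the spectral theorem, $\mathcal D(\Pi_tf)\leq t^{-1}\|\Pi_{t/2}f\|_2^2$. Taking $s$ to be a small multiple of $t$, we find that $h(t)=\ell_t^d\|\Pi_tf\|_2^2$ satisfies $h(t)\leq\frac12h(t/2)+C\|f\|_1^2$. Since $h(0+)=0$ for $f\in L^1\cap L^2$, we get $h\leq C\|f\|_1^2$. Symmetry and the semigroup property yield (i).

(ii) Let $u=\ell_t^{-1}\|\sup_{s\leq t}|Z_s-z|\|_{L^p(\P)}$, which is finite. For $1/n\leq\ell_t$, the Burkholder--Davis--Gundy inequality, \eqref{eq:scaling} and \eqref{eq:Q} give $u\leq C_p(1+|z|/\ell_t+u)^\alpha$. This implies (ii).

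(iii) In both cases $Z$ must hit the sphere of radius $a$ and then move a distance $\delta$. Until it has done so after the hitting time, it stays in $B_{3R}$, where $Q\leq C\omega(R)^2\mathrm{Id}$. The exponential martingale inequality gives the claim.

(iv) By (i) and (ii) there is an annulus $U=\{\epsilon\ell_t\leq|w|\leq\ell_t/\epsilon\}$, with $\epsilon=\epsilon(L)$, such that $\Pi_{t/4}(z,U)\geq1/2$ for all $|z|\leq L\ell_t$. On a slightly larger annulus, $Q$ is comparable to $(\ell_t^2/t)\mathrm{Id}$. This annulus is connected because $d\geq2$. Moser's Harnack inequality for uniformly parabolic equations \cite{Mos64} gives, for the transition densities,
\[
\inf_U\Pi_{t/2}(z,\cdot)\geq c_L\sup_U\Pi_{t/4}(z,\cdot)\geq c_L\ell_t^{-d}.
\]
We conclude from $\Pi_t(z,w)\geq\int_U\Pi_{t/2}(z,y)\Pi_{t/2}(w,y)\,dy$.
\end{proof}

\section{The quenched Aronson estimate}\label{sec:main}

By translation invariance we take $x=0$, and we write $\theta_t=S_{0,t}\delta_0$. We also fix a \emph{reference particle} $X$. Given $W$, this is a Markov process started at $0$ with transition kernels $K_{s,t}$; each argument uses it only at countably many deterministic times. Let $\F_s$ be generated by $W$ and $X$ up to time $s$. The later increments of $W$ are independent of $\F_s$. Hence, for every $\F_s$-measurable function $f\geq0$ and Borel set $V$,
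\begin{equation}\label{eq:frame}
\E\Big[\int_{X_t+V}S_{s,t}f\,\Big|\,\F_s\Big]=\int f(X_s+z)\,q_{t-s}(z,V)\,dz.
\end{equation}
Since $\bar X_t=\E[X_t|W]$, Jensen's inequality and Lemma \ref{lem:two}(ii) give
\begin{equation}\label{eq:centre}
\E|X_t-\bar X_t|^p\leq C_p\ell_t^p.
\end{equation}

\subsection{From mass bounds to pointwise bounds}

\begin{proposition}[Moser iteration]\label{prop:moser}
For every finite measure $\mu\geq0$, the measure $S_{s,t}\mu$ almost surely has a bounded density, and
\[
\E\|S_{s,t}\mu\|_\infty^2\leq C\ell_{t-s}^{-2d}\mu(\R^d)^2.
\]
\end{proposition}

\begin{proof}
We may take $s=0$. For a Gaussian mollifier $\eta$, Lemma \ref{lem:two}(i) gives
\[
\E\|\eta*S_{0,t}\mu\|_2^2=\iiint(\eta*\eta)(w)\,q_t(x-x',dw)\,\mu(dx)\mu(dx')\leq C\ell_t^{-d}\mu(\R^d)^2.
\]
Removing the mollifier, $S_{0,t}\mu$ has a density in $L^2$ that obeys the same bound. Applying this to $f^p$, and using \eqref{eq:jensen} and Jensen's inequality, we obtain
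\[
\E\|S_{0,t}f\|_{2p}^2\leq\big(\E\|S_{0,t}(f^p)\|_2^2\big)^{1/p}\leq(C\ell_t^{-d})^{1/p}\|f\|_p^2.
\]
Let $t_j=(1-2^{-j})t$. We use this estimate with $p=2^j$ on $[t_j,t_{j+1}]$, conditionally on the past. By \eqref{eq:scaling},
\[
\E\|S_{0,t}\mu\|_{2^N}^2\leq\E\|S_{0,t_N}\mu\|_{2^N}^2\leq\mu(\R^d)^2\prod_{j=0}^{N-1}\big(C2^{jd/\beta}\ell_t^{-d}\big)^{2^{-j}}.
\]
The product converges to $C\ell_t^{-2d}$, and Fatou's lemma finishes the proof.
\end{proof}

In particular, $K_{0,t}(x,\cdot)$ has a density $k_t(x,\cdot)$, which we choose jointly measurable. Next we localize the estimate around the reference particle.

\begin{proposition}\label{prop:local}
Let $s<t$ and $R=\rho\,\ell_{t-s}$ with $\rho\geq1$. Let $(U,V)$ be either $(B_R,B_{2R}^c)$ or $(B_{2R}^c,B_R)$. If $f\geq0$ is $\F_s$-measurable, integrable, and vanishes outside $X_s+U$, then
\[
\E\big[\|S_{s,t}f\|_{L^\infty(X_t+V)}\,\big|\,\F_s\big]\leq C\ell_{t-s}^{-d}\,e^{-c\rho^\beta}\|f\|_1.
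\]
\end{proposition}

\begin{proof}
All expectations here are conditional on $\F_s$. Put $t_j=t-2^{-j}(t-s)$ and $\delta_j=2^{-j/4}R/20$, so that $\sum_{j\geq0}\delta_j<R/2$. Let $U_0=U$, and let $U_{j+1}$ be the closed $\delta_j$-neighbourhood of $U_j$. Starting from $f_0=f$, split
\[
S_{t_j,t_{j+1}}f_j=f_{j+1}+g_{j+1}
\]
into its parts inside and outside $X_{t_{j+1}}+U_{j+1}$. By \eqref{eq:scaling}, $R^2/((t-s)\omega(R)^2)\geq\rho^\beta$. Therefore \eqref{eq:frame} and Lemma \ref{lem:two}(iii) give
\[
\E\|g_{j+1}\|_1\leq C\exp(-c2^{j/2}\rho^\beta)\|f\|_1.
\]
Now $S_{s,t}f=S_{t_N,t}f_N+\sum_{j=1}^NS_{t_j,t}g_j$. The distance from $U_N$ to $V$ exceeds $R/2$. By the same two results, the expected mass of the first term in $X_t+V$ tends to zero as $N\to\infty$. Hence $S_{s,t}f=\sum_{j\geq1}S_{t_j,t}g_j$ almost everywhere in $X_t+V$. By Proposition \ref{prop:moser},
\[
\sum_{j\geq1}\E\|S_{t_j,t}g_j\|_\infty\leq C\ell_{t-s}^{-d}\sum_{j\geq1}2^{jd/\beta}\,\E\|g_j\|_1,
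\]
and the claim follows.
\end{proof}

\subsection{The upper bound}

We measure the tails of the cloud by the random quantity
\[
T_t(R)=\iint\one_{\{|y-y'|>R\}}\,\theta_t(y)\theta_t(y')\,dy\,dy'.
\]
The next proposition is the main step, and it holds for every $\alpha\in(0,1)$.

\begin{proposition}[Chaining along tracers]\label{prop:entropy}
There is $c_0=c_0(d,\alpha)>0$ with the following property. Let $t,R>0$ and $b\geq1$, let $J\geq0$ be an integer, and set $a_j=2^j+b\,2^{\alpha j}$. If
\begin{equation}\label{eq:Sigma}
\Sigma:=\sqrt{\frac{t}{R^\beta}}\,\sum_{j=0}^J2^{-\alpha j}\sqrt{a_j}+\frac{\sqrt{\kappa\,t\,a_J}}{R}<c_0,
\end{equation}
then $\P\big(T_t(R)>\exp(-2^J)\big)\leq e^{-b}$.
\end{proposition}

\begin{proof}
Let $T^n$ be the analogue of $T_t(R)$ for $K^n$, and let $G=\{T^n>\exp(-2^J)\}$. Almost surely $T_t(R)\leq\liminf T^n$, so it suffices to show that $\P(G)\leq e^{-b}$ for large $n$. Fix $n$ so large that \eqref{eq:Sigma} holds with $\kappa_n$ in place of $\kappa$, and let $\Sigma$ now denote that quantity. We may assume $c_0\leq1$. We suppose that $\P(G)>e^{-b}$ and show that $\Sigma\geq c$, which is a contradiction for small $c_0$.

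\smallskip
\emph{Step 1: the tilted measure.}
Write $W^n(dt,x)=\sigma^n(x)\,dw_t$ for a cylindrical Brownian motion $w$, and put $D=2d$. Two solutions of \eqref{eq:sde} started at $0$, with independent molecular noises, form a process $\bX=(X^1,X^2)$ in $\R^D$ with
\[
d\bX=\sigma(\bX)\,dw+\sqrt{2\kappa_n}\,d\bB.
\]
The maps $\sigma^n$ and $\sigma$ are smooth and bounded. They are $\alpha$-H\"older in Hilbert--Schmidt norm, uniformly in $n$. The function of $(w,\bB)$ given by
\[
\Psi=\frac{\one_G\,\one_{\{|X^1_t-X^2_t|>R\}}}{\P(G)\,T^n}
\]
is a probability density, and
\begin{equation}\label{eq:Psi}
\Psi\leq\exp(b+2^J),\qquad\E[\Psi|w]\leq e^b.
\end{equation}

For $0\leq j\leq J$ put $r_j=2^{-j}R$. The $j$-th tracer is
\begin{equation}\label{eq:tracer}
dY^j_s=\sigma(Y^j_s)\,dw_s+r_j\int u\,N^j(ds,du),\qquad Y^j_0=0,
\end{equation}
where $N^j$ is a point process on $(0,t]$ with marks in $\Z^D\setminus\{0\}$. Let $Z^j=\bX-Y^j$, and let $u^j_s$ be a lattice point nearest to $Z^j_{s-}/r_j$. Under a measure $\P'$ extending the law of $(w,\bB)$, we let $N^j$ produce the mark $u^j_s$ at rate
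\[
\lambda^j_s=\frac{a_j}{t}\,|u^j_s|^2\,\one_{\{|u^j_s|\geq D+4\}}.
\]
This is done by thinning Poisson measures that are independent of each other and of $(w,\bB)$. Between jumps, $Y^j$ follows the flow of $\sigma\,dw$, which is defined pathwise. Thus, given the entire path $(w,\bB)$, the $N^j$ are independent and have the stated rates.

Let $\phi_j(z)=\log(1+|z|^2/r_j^2)$. Before a jump with mark $u$ we have $|Z^j|\geq r_j|u|/2$, and afterwards $|Z^j|\leq r_j\sqrt D/2$. So the jump lowers $\phi_j(Z^j)$ by at least $\log(|u|^2/(D+4))\geq\log|u|$. Define
\[
F_j(x,y)=(\sigma(x)-\sigma(y))^*\nabla\phi_j(x-y).
\]
Since $\phi_j\geq0$ and $|D^2\phi_j(z)|\leq C(r_j+|z|)^{-2}$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\iint\log|u|\,N^j(ds,du)\leq\int_0^tF_j(\bX,Y^j)\cdot dw+\sqrt{2\kappa_n}\int_0^t\nabla\phi_j(Z^j)\cdot d\bB+Ct\big(r_j^{-\beta}+\kappa_nr_j^{-2}\big).
\end{equation}
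The integrands are bounded. Stopping at successive jumps therefore shows that there is no explosion and that the left side has finite $\P'$-mean.

Set $\Q=\Psi\P'$. This does not change the conditional law of the $N^j$ given $(w,\bB)$. Hence
\[
e_j:=\E_\Q\int_0^t\lambda^j_s\log|u^j_s|\,ds=\E_\Q\iint\log|u|\,N^j(ds,du),
\]
and $e_j$ is finite because $\Psi$ is bounded. Let $A=1+\max_je_j/a_j$. The choice of $\lambda^j$ gives
\begin{equation}\label{eq:tracking}
\E_\Q\int_0^t|Z^j_s|^2\,ds\leq Cr_j^2\Big(t+\frac{t\,e_j}{a_j}\Big)\leq CAt\,r_j^2.
\end{equation}

\smallskip
\emph{Step 2: the entropies.}
Let $\P_0$ be the measure under which $(w,\bB)$ has its original law and, independently of it, the $N^j$ are independent Poisson processes producing each mark $u$ at rate $(a_j/t)|u|^{-D-1}$. The tracers are still given by \eqref{eq:tracer}.

By the likelihood formula for point processes \cite{Jac75}, rates $\lambda_s(u)$ have relative entropy $\E\int\sum_u(\lambda\log(\lambda/\pi)-\lambda+\pi)\,ds$ with respect to Poisson rates $\pi(u)$. The $\Q$-mean of the relative entropy of $N^j$ given $(w,\bB)$ is therefore at most $(D+3)e_j+Ca_j\leq CAa_j$.

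For $i\leq J$ let $H_i$ be the relative entropy of $\Q$ with respect to $\P_0$ on the $\sigma$-field generated by $(w,N^0,\dots,N^i)$. Let $H_{J+1}$ be the relative entropy for all the variables, including $\bB$. We use the chain rule, convexity of entropy to average out $\bB$, and \eqref{eq:Psi}. Since $b\leq a_0$ and $\sum_{j\leq i+1}a_j\leq Ca_i$, we obtain
\begin{equation}\label{eq:H}
H_i\leq H_{i+1}\leq CAa_i\qquad(0\leq i\leq J).
\end{equation}

Let $f$ be bounded and predictable for the filtration of the variables that define $H_i$. For $\vartheta>0$, the variable $\exp(\vartheta\int f\cdot dw-\frac{\vartheta^2}2\int|f|^2ds)$ has $\P_0$-mean one. The entropy inequality, optimized in $\vartheta$, gives
\begin{equation}\label{eq:transport}
\E_\Q\int_0^tf\cdot dw\leq\Big(2H_i\,\E_\Q\int_0^t|f|^2ds\Big)^{1/2}.
\end{equation}
For $i=J+1$ the same holds with $\bB$ in place of $w$.

\smallskip
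\emph{Step 3: chaining.}
We claim that
\begin{equation}\label{eq:holder}
|F_j|\leq Cr_j^{\alpha-1},\qquad|F_j(x',y)-F_j(x,y)|\leq Cr_j^{-1}|x'-x|^\alpha.
\end{equation}
The first bound follows from $|\nabla\phi_j(z)|\leq C(r_j+|z|)^{-1}$. For the second, let $z=x-y$ and $z'=x'-y$, and assume without loss of generality that $|z|\leq|z'|$. The bounds on the first two derivatives of $\phi_j$ give
\[
|\nabla\phi_j(z')-\nabla\phi_j(z)|\leq C|z'-z|^\alpha(r_j+|z|)^{-1-\alpha}.
\]
The difference in \eqref{eq:holder} is at most $C|z'-z|^\alpha|\nabla\phi_j(z')|+C|z|^\alpha|\nabla\phi_j(z')-\nabla\phi_j(z)|$, which proves the claim.

Put $Y^{J+1}=\bX$. Since $F_j(y,y)=0$,
\[
F_j(\bX,Y^j)=\sum_{i=j}^J\big(F_j(Y^{i+1},Y^j)-F_j(Y^i,Y^j)\big).
\]
The $i$-th term involves only the variables that define $H_{i+1}$. By \eqref{eq:tracking} and Jensen's inequality, $\E_\Q\int_0^t|Y^{i+1}-Y^i|^{2\alpha}ds\leq CA^\alpha t\,r_i^{2\alpha}$. Combining \eqref{eq:H}, \eqref{eq:transport} and \eqref{eq:holder},
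\begin{equation}\label{eq:chain}
\E_\Q\int_0^tF_j(\bX,Y^j)\cdot dw\leq\frac{CA^{(1+\alpha)/2}}{r_j}\sum_{i=j}^J\sqrt{t\,a_i}\,r_i^\alpha\leq C2^jA^{(1+\alpha)/2}\,\Sigma.
\end{equation}
The integral against $\bB$ in \eqref{eq:ito} contributes at most $C\sqrt{\kappa_ntAa_J}/r_j\leq C2^j\sqrt A\,\Sigma$. The last term of \eqref{eq:ito} is at most $C2^j\Sigma^2$. Since $a_j\geq2^j$ and $\Sigma\leq1$, we conclude that $A\leq1+CA^{(1+\alpha)/2}$. As $A$ is finite and $\alpha<1$, this gives $A\leq C$.

\smallskip
\emph{Step 4: conclusion.}
Let $\phi(z)=\log(1+|z|^2/R^2)$ on $\R^d$, and apply It\^o's formula to $\phi(X^1-X^2)$. The integrand against $w$ is $F(\bX)$, where
\[
F(x^1,x^2)=(\sigma^n(x^1)-\sigma^n(x^2))^*\nabla\phi(x^1-x^2).
\]
This function is symmetric in its two arguments. By the proof of \eqref{eq:holder}, it is bounded by $CR^{\alpha-1}$ and is $\alpha$-H\"older on $\R^D$ with constant $C/R$. Write
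\[
F(\bX)=F(Y^0)+\sum_{i=0}^J\big(F(Y^{i+1})-F(Y^i)\big).
\]
By \eqref{eq:transport}, the first term contributes at most $C\sqrt{t\,a_0}\,R^{\alpha-1}\leq C\Sigma$. The sum is bounded as in \eqref{eq:chain} with $j=0$. The integral against $\bB$ and the It\^o correction are bounded as in Step 3. Since $|X_t^1-X_t^2|>R$ under $\Q$,
\[
\log2\leq\E_\Q\,\phi(X^1_t-X^2_t)\leq C\Sigma.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:critical}
Let $\alpha\geq1/2$, $\kappa=0$ and $t>0$. Almost surely, for all large integers $R$,
\[
T_t(R)\leq\exp\Big(-\exp\big(c\sqrt{R^\beta/t}\big)\Big).
\]
In particular, $\theta_t$ admits no lower bound of the form $c'\exp(-C'|y|^q)$.
\end{corollary}

\begin{proof}
The sum in \eqref{eq:Sigma} is at most $J+1+C\sqrt b$. For large $R$ we may therefore take $J=b=\lfloor\epsilon\sqrt{R^\beta/t}\rfloor$ with $\epsilon$ small. The Borel--Cantelli lemma gives the bound. The last statement follows from $T_t(R)\geq\int_{B_1}\theta_t\int_{B_{R+1}^c}\theta_t$.
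\end{proof}

\emph{From now on $\alpha<1/2$.}

\begin{corollary}\label{cor:tail}
For all $t,R>0$, with $\Phi=\Phi(t,R)$,
\[
\P\big(T_t(R)>e^{-c\Phi}\big)\leq C\exp(-c\Phi^{1-2\alpha}).
\]
\end{corollary}

\begin{proof}
We may assume that $\Phi$ is large. If $R\leq t$, then $\Phi=R^2/t$. Lemma \ref{lem:two}(iii) gives $\E T_t(R)\leq Ce^{-c\Phi}$, and Markov's inequality applies.

If $R>t$, then $R^\beta/t\geq\Phi^{1-2\alpha}$ and $\kappa t/R^2\leq1/\Phi$. Choose $J$ with $\epsilon\Phi/2<2^J\leq\epsilon\Phi$, and let $b=2^{(1-2\alpha)J}$. The sum in \eqref{eq:Sigma} is at most $C\sqrt b$, and $a_J\leq2^{J+1}$. Hence $\Sigma\leq C\epsilon^{1/2-\alpha}+C\epsilon^{1/2}$, and Proposition \ref{prop:entropy} applies for small $\epsilon$.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $R=\rho\ell_t$ with $\rho\geq1$, and let $\Phi=\Phi(t,R)$. For every $p\geq1$,
\[
\P\Big(\|\theta_t\|_{L^\infty(B(X_t,2R)^c)}>\ell_t^{-d}e^{-c\Phi}\Big)\leq C_p\rho^{-p}.
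\]
\end{proposition}

\begin{proof}
We may assume that $\rho$ is large, and hence so is $\Phi\geq\rho^2$. Let $s=t-t/\Phi^2$. By \eqref{eq:scaling} and $\beta>1$, we have $\Phi\leq\ell_t/\ell_{t-s}\leq\Phi^2$. Split $\theta_s=f+g$ into its parts inside and outside $B(X_s,R)$. Proposition \ref{prop:local} gives
\[
\E\|S_{s,t}f\|_{L^\infty(B(X_t,2R)^c)}\leq C\Phi^{2d}\ell_t^{-d}e^{-c\Phi}.
\]
Next, $\E[\|g\|_1|W]=T_s(R)$ and $\Phi(s,R)\geq\Phi$. By Corollary \ref{cor:tail} and Markov's inequality, the $\F_s$-measurable event $\{\|g\|_1\leq e^{-c\Phi}\}$ has probability at least $1-C\exp(-c\Phi^{1-2\alpha})$. On this event Proposition \ref{prop:moser} gives
\[
\E[\|S_{s,t}g\|_\infty|\F_s]\leq C\Phi^{2d}\ell_t^{-d}e^{-c\Phi}.
\]
We apply Markov's inequality to both parts and decrease $c$.
\end{proof}

\subsection{The lower bound and the two-sided estimate}

We first show that clouds released from nearby points overlap.

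\begin{lemma}\label{lem:overlap}
If $L\geq1$ and $|x-x'|\leq L\ell_t$, then $\E\int k_t(x,y)\wedge k_t(x',y)\,dy\geq c_L$.
\end{lemma}

\begin{proof}
Write $k$ and $k'$ for the two densities. Mollifying as in Proposition \ref{prop:moser} and using Lemma \ref{lem:two}(iv), we get $\E\int kk'\geq c_L\ell_t^{-d}$. On the other hand $kk'\leq(k\wedge k')^{1/2}(k+k')^{3/2}$, and
\[
\E\int(k+k')^3\leq2\,\E\|k+k'\|_\infty^2\leq C\ell_t^{-2d}.
\]
The Cauchy--Schwarz inequality gives the result.
\end{proof}

\begin{proposition}[Steering and merging]\label{prop:coupling}
Let $R=\rho\ell_t$ with $\rho\geq1$. There is a number $M\in[1,e^{C\Phi(t,R)}]$ such that, for all $|z|\leq R$ and $p\geq1$,
\begin{equation}\label{eq:shift}
\E\int\big(\theta_t(y)-M\theta_t(y+z)\big)_+\,dy\leq C_p\rho^{-p}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: steering.}
For a unit vector $e$, draw two independent points from $K_{s,s+h}(x,\cdot)$ and keep the one with the larger $e$-coordinate. Its law $K^e_{s,s+h}(x,\cdot)$ satisfies $K^e\leq2K$. Since $\E K$ is centred at $x$,
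\begin{equation}\label{eq:gain}
\E\int e\cdot(y-x)\,K^e_{s,s+h}(x,dy)=\frac12\int|e\cdot w|\,q_h(0,dw)\geq v\,\ell_h
\end{equation}
for some $v=v(d,\alpha)\in(0,1]$. Indeed, by Lemma \ref{lem:two}(i) and (ii), the slab $\{|e\cdot w|\leq\epsilon\ell_h\}$ has $q_h(0,\cdot)$-measure at most $1/2$ when $\epsilon$ is small.

\smallskip
\emph{Step 2: the coupling.}
Let $N=\lceil\Phi(t,8R/v)\rceil$, $h=t/N$ and $r=\ell_h$. Then $R\leq vNr/8$, and $\rho^2\leq N\leq C\Phi(t,R)$ by \eqref{eq:Phi}. We set $M=2^N$.

Given $W$, we define a chain $(U_i,V_i)_{i\leq N}$ started at $(x,x+z)$. Write $K_i=K_{ih,(i+1)h}$ and $\zeta_i=|V_i-U_i|/r$, and let $L\geq1$ be a constant fixed below.
\begin{itemize}
\item If $\zeta_i>L$, draw $U_{i+1}$ from $K_i(U_i,\cdot)$ and, independently, $V_{i+1}$ from $K_i^e(V_i,\cdot)$, where $e$ points from $V_i$ to $U_i$.
\item If $\zeta_i\leq L$, draw the pair from the maximal coupling of $K_i(U_i,\cdot)$ and $K_i(V_i,\cdot)$.
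\end{itemize}
Once the two points coincide they stay together. Given $W$, the law of $U_N$ is $K_{0,t}(x,\cdot)$, and the law of $V_N$ is at most $MK_{0,t}(x+z,\cdot)$. Evaluating both on the set where $k_t(x,\cdot)>Mk_t(x+z,\cdot)$ gives
\begin{equation}\label{eq:forward}
\E\int\big(k_t(x,y)-Mk_t(x+z,y)\big)_+\,dy\leq\P(U_N\neq V_N).
\end{equation}

\smallskip
\emph{Step 3: the chain merges.}
Let $\mathcal G_i$ be generated by $W$ up to time $ih$ and by the chain up to step $i$. Then $K_i$ is independent of $\mathcal G_i$. Let $\Delta_i$ be the increment of $(V-U)/r$ from step $i$ to step $i+1$. Take an additional, conditionally independent sample $V'$ from $K_i(V_i,\cdot)$, and write
\[
r\Delta_i=(V_{i+1}-V')+\big((V'-U_{i+1})-(V_i-U_i)\big).
\]
Given $\mathcal G_i$, the law of $V_{i+1}-V'$ is at most $2q_h(0,\cdot)$, and the law of $V'-U_{i+1}$ is $q_h(V_i-U_i,\cdot)$. Lemma \ref{lem:two}(ii) therefore gives
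\begin{equation}\label{eq:increments}
\E[|\Delta_i|^p|\mathcal G_i]\leq C_p(1+\zeta_i)^{\alpha p}.
\end{equation}
For vectors $a\neq0$ and $\Delta$ we have $|a+\Delta|\leq|a|+a\cdot\Delta/|a|+|\Delta|^2/(2|a|)$. With \eqref{eq:gain} and \eqref{eq:increments}, this shows that on $\{\zeta_i>L\}$
\[
\E[\zeta_{i+1}-\zeta_i|\mathcal G_i]\leq-v+C\zeta_i^{2\alpha-1}\leq-v/2,
\]
where we fix $L$ large and use $\alpha<1/2$. On $\{\zeta_i\leq L\}$ the conditional drift is at most $C$.

Let $\mathcal M$ be the martingale part of $\zeta$, and let $\mathcal N$ be the number of $i<N$ with $\zeta_i\leq L$. Since $\zeta_0\leq vN/8$,
\begin{equation}\label{eq:doob}
0\leq\zeta_N\leq-\tfrac38vN+C\mathcal N+\mathcal M_N,\qquad\zeta_i\leq CN+|\mathcal M_i|.
\end{equation}
For $p\geq2$ let $m=\|\max_{i\leq N}|\mathcal M_i|\|_{L^p(\P)}$, which is finite by \eqref{eq:increments}. Burkholder's inequality, \eqref{eq:increments} and the second bound in \eqref{eq:doob} give $m\leq C_p\sqrt N(N+m)^\alpha$. Hence $m\leq C_pN^{1/2+\alpha}$, and
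\[
\P(\mathcal M_N>vN/8)\leq C_pN^{-p(1/2-\alpha)}.
\]
Outside this event, \eqref{eq:doob} forces $\mathcal N\geq cN$. By Lemma \ref{lem:overlap}, each visit to $\{\zeta\leq L\}$ leads to merging with conditional probability at least $c_L$. So $\P(\mathcal N\geq cN,\,U_N\neq V_N)\leq(1-c_L)^{cN}$. As $p$ is arbitrary and $N\geq\rho^2$, the right side of \eqref{eq:forward} is at most $C_p\rho^{-p}$ for every $p$.

\smallskip
\emph{Step 4: time reversal.}
By Proposition \ref{prop:flow}(iii), for almost every $(x,y)$,
\[
\E\big(k_t(x,y)-Mk_t(x,y+z)\big)_+=\E\big(k_t(y,x)-Mk_t(y+z,x)\big)_+.
\]
By translation invariance, both sides are functions of $y-x$. The integral of the left side in $y$ thus equals the integral of the right side in $x$. These are the left sides of \eqref{eq:shift} and \eqref{eq:forward}.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $R=\rho\ell_t$ with $\rho\geq1$, and let $\Phi=\Phi(t,R)$. For every $p\geq1$,
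\[
\P\Big(\essinf_{B(X_t,R)}\theta_t<\ell_t^{-d}e^{-C\Phi}\Big)\leq C_p\rho^{-p}.
\]
\end{proposition}

\begin{proof}
Let $s=t/2$. Apply Proposition \ref{prop:coupling} at time $s$ with radius $2R$, so that $M\leq e^{C\Phi}$ by \eqref{eq:Phi}. Given $W$, the point $X_s$ has density $\theta_s$. Hence, for $|z|\leq2R$,
\[
\P\Big(\theta_s(X_s+z)\leq\frac{\theta_s(X_s)}{2M}\Big)\leq2\,\E\int\big(\theta_s(y)-M\theta_s(y+z)\big)_+dy\leq C_p\rho^{-p}.
\]
Moreover, by \eqref{eq:centre} and $\Phi\geq\rho^2$,
\[
\P\big(\theta_s(X_s)\leq\ell_t^{-d}e^{-\Phi}\big)\leq C\rho^de^{-\Phi}+\P(|X_s-\bar X_s|\geq R)\leq C_p\rho^{-p}.
\]
Put $\delta=\ell_t^{-d}e^{-\Phi}/(2M)$, and let $H=\{y\in B(X_s,2R):\theta_s(y)<\delta\}$. Integrating the two bounds over $z$, and using that $p$ is arbitrary, we get $\E|H|\leq C_p\rho^{-p}\ell_t^d$.

For $j\geq0$ let $A_j=\{y:2^{j+1}R\leq|y-X_s|<2^{j+2}R\}$. Then $\theta_s\geq\delta(1-\one_H-\sum_j\one_{A_j})$, and therefore
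\[
\theta_t\geq\delta\Big(1-S_{s,t}\one_H-\sum_{j\geq0}S_{s,t}\one_{A_j}\Big).
\]
Proposition \ref{prop:moser} gives $\E\|S_{s,t}\one_H\|_\infty\leq C_p\rho^{-p}$. Proposition \ref{prop:local} with radius $2^jR$ gives
\[
\sum_{j\geq0}\E\|S_{s,t}\one_{A_j}\|_{L^\infty(B(X_t,R))}\leq C\sum_{j\geq0}(2^j\rho)^de^{-c(2^j\rho)^\beta}\leq C_p\rho^{-p}.
\]
By Markov's inequality, $\theta_t\geq\delta/2$ almost everywhere in $B(X_t,R)$, with probability at least $1-C_p\rho^{-p}$. Since $\Phi\geq1$, we have $\delta/2\geq\ell_t^{-d}e^{-C\Phi}$.
\end{proof}

It remains to combine the two bounds over dyadic radii.

\begin{theorem}[Quenched Aronson estimate]\label{thm:main}
Let $W$ satisfy Assumption \ref{ass:noise} with $\alpha<1/2$. For every $\kappa\in[0,1]$, $t>0$ and $x\in\R^d$ there is a random variable $\mathcal E\geq0$ such that almost surely, for almost every $y$,
\[
c\,\Phi(t,|y-\bar X_t|)-\mathcal E\leq-\log\big(\ell_t^d\,k_t(x,y)\big)\leq C\,\Phi(t,|y-\bar X_t|)+\mathcal E.
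\]
The constants $c,C>0$ depend only on $d$ and $\alpha$, and $\E\mathcal E^p\leq C_p(d,\alpha)$ for every $p\geq1$.
\end{theorem}

\begin{proof}
Take $x=0$ and $R_j=2^j\ell_t$ for $j\geq0$. Let $\Omega_j$ be the event that, almost everywhere,
\[
\ell_t^d\theta_t\geq e^{-C\Phi(t,R_j)}\ \text{ in }B(\bar X_t,R_j/2)\qquad\text{and}\qquad\ell_t^d\theta_t\leq e^{-c\Phi(t,R_j)}\ \text{ outside }B(\bar X_t,3R_j).
\]
It depends only on $W$. By Propositions \ref{prop:upper} and \ref{prop:lower} and by \eqref{eq:centre}, $\P(\Omega_j^c)\leq C_p2^{-jp}$. Let $\mathcal J$ be the least $j$ such that $\Omega_i$ occurs for all $i\geq j$. Then $\E2^{p\mathcal J}\leq C_p$ for every $p$. We set
\[
\mathcal E=C_12^{\gamma\mathcal J}+\log_+\big(\ell_t^d\|\theta_t\|_\infty\big),
\]
with $C_1=C_1(d,\alpha)$ large. Its moments are bounded as claimed, by Proposition \ref{prop:moser}.

Write $R=|y-\bar X_t|$. For the lower bound on $\theta_t(y)$, use $\Omega_j$ for the least $j\geq\mathcal J$ with $R_j>2R$. By \eqref{eq:Phi}, $\Phi(t,R_j)\leq2^{\gamma\mathcal J}+4^\gamma\Phi(t,R)$, which gives the second inequality.

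For the upper bound, suppose first that $R\geq3R_{\mathcal J}$. Use $\Omega_j$ for the $j\geq\mathcal J$ with $3R_j\leq R<6R_j$, and note that $\Phi(t,R_j)\geq6^{-\gamma}\Phi(t,R)$. If instead $R<3R_{\mathcal J}$, then $\Phi(t,R)\leq3^\gamma2^{\gamma\mathcal J}$, and the first inequality follows from the definition of $\mathcal E$.
\end{proof}

\begin{thebibliography}{GGM24}

\bibitem[AAV18]{AAV18}
A.~Asadi, E.~Abbe and S.~Verd\'u. Chaining mutual information and tightening generalization bounds. \emph{Advances in Neural Information Processing Systems} 31, 2018.

\bibitem[Aro67]{Aro67}
D.~G. Aronson. Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.} 73, 1967.

\bibitem[BC17]{BC17}
G.~Barraquand and I.~Corwin. Random-walk in Beta-distributed random environment. \emph{Probab. Theory Related Fields} 167, 2017.

\bibitem[BGK98]{BGK98}
D.~Bernard, K.~Gaw\k{e}dzki and A.~Kupiainen. Slow modes in passive advection. \emph{J. Stat. Phys.} 90, 1998.

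\bibitem[BP88]{BP88}
M.~T. Barlow and E.~A. Perkins. Brownian motion on the Sierpinski gasket. \emph{Probab. Theory Related Fields} 79, 1988.

\bibitem[CF23]{CF23}
A.~Clini and B.~Fehrman. A central limit theorem for nonlinear conservative SPDEs. Preprint, 2023.

\bibitem[CSS99]{CSS99}
M.~Cranston, M.~Scheutzow and D.~Steinsaltz. Linear expansion of isotropic Brownian flows. \emph{Electron. Commun. Probab.} 4, 1999.

\bibitem[CSS00]{CSS00}
M.~Cranston, M.~Scheutzow and D.~Steinsaltz. Linear bounds for stochastic dispersion. \emph{Ann. Probab.} 28, 2000.

\bibitem[DFG20]{DFG20}
N.~Dirr, B.~Fehrman and B.~Gess. Conservative stochastic PDE and fluctuations of the symmetric simple exclusion process. Preprint, 2020.

\bibitem[DG22]{DG22}
A.~Dunlap and Y.~Gu. A quenched local limit theorem for stochastic flows. \emph{J. Funct. Anal.} 282, 2022.

\bibitem[DGP25]{DGP25}
T.~D. Drivas, L.~Galeati and U.~Pappalettera. Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211.

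\bibitem[GGM24]{GGM24}
L.~Galeati, F.~Grotto and M.~Maurelli. Anomalous regularization in Kraichnan's passive scalar model. arXiv:2407.16668.

\bibitem[GLP26]{GLP26}
L.~Galeati, E.~Luongo and U.~Pappalettera. Anomalous properties of 2D active scalars perturbed by rough transport noise. arXiv:2609.25897.

\bibitem[Hak03]{Hak03}
V.~Hakulinen. Passive advection and the degenerate elliptic operators $M_n$. \emph{Comm. Math. Phys.} 235, 2003.

\bibitem[Jac75]{Jac75}
J.~Jacod. Multivariate point processes: predictable projection, Radon--Nikodym derivatives, representation of martingales. \emph{Z. Wahrsch. Verw. Gebiete} 31, 1975.

\bibitem[Kra68]{Kra68}
R.~H. Kraichnan. Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} 11, 1968.

\bibitem[Kun90]{Kun90}
H.~Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

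\bibitem[LJR02]{LJR02}
Y.~Le Jan and O.~Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.} 30(2):826--873, 2002.

\bibitem[Mos64]{Mos64}
J.~Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.} 17, 1964.

\bibitem[Nas58]{Nas58}
J.~Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80, 1958.

\bibitem[Row24]{Row24}
K.~Rowan. On anomalous diffusion in the Kraichnan model and correlated-in-time variants. \emph{Arch. Ration. Mech. Anal.} 248, 2024.

\bibitem[Sob26]{Sob26}
A sharp $W^{s,p}$ threshold for Kraichnan's passive scalar. Preprint, arXiv:2612.46979.

\end{thebibliography}
\end{document}
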